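\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}
\usepackage[T1]{fontenc}

\title{Monge-Amp\`ere singularities without holomorphic disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\cb}{\overline{\mathbb{B}}}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}

\begin{document}

\begin{abstract}
We construct plurisubharmonic solutions of $\det(u_{j\bar k})=1$ in the unit ball of $\cc^n$, $n\geq2$, whose singular set is nonempty and contains no holomorphic disk. These solutions are not harmonic along any holomorphic disk. So the natural complex analogue of the smoothness of strictly convex solutions to the real Monge-Amp\`ere equation is false. The examples can be taken of class $C^\beta$ for all $\beta<2-2/n$, which is optimal up to the endpoint.
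\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the shape of the singularities of solutions to the complex Monge-Amp\`ere equation
\begin{equation}\label{eq:ma}
\MA(u):=\det(u_{j\bar k})=1
\end{equation}
in dimension $n\geq 2$. By a solution we mean a continuous plurisubharmonic (psh) function satisfying \eqref{eq:ma} in the sense of Bedford and Taylor \cite{bt}. Its \emph{singular set} $\Sing(u)$ is the set of points near which it is not $C^2$. Elsewhere $u$ is real analytic, and is the potential of a Ricci-flat K\"ahler metric.

For the real equation $\det D^2u=1$ the picture is well understood. A convex solution is smooth where it is strictly convex, and through every singular point passes a segment along which it is affine (see \cite{caffarelli, mooney}). Much of the regularity theory consists in ruling out such segments, or in counting them.

\medskip

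In the complex setting one replaces segments by holomorphic disks, and affine functions by harmonic ones. The known examples fit this dictionary. B\l ocki \cite{blocki} observed that
$$(1+\abs{x_1}^2)\abs{(x_2,\dots,x_n)}^{2-2/n}$$
has a smooth positive Monge-Amp\`ere density; it is singular along a complex line, on which it vanishes. The solutions of He \cite{he} are singular along a hyperplane. Much rougher solutions were recently found by J.~Wang and W.~Wang \cite{ww}, but their singular sets still contain complex curves. Following the real model, S.~and \.Z.~Dinew \cite{dinew} and Collins and Mooney \cite{cm} gave sharp conditions under which the minimum set of a solution contains no analytic subset of a given dimension.

This raises two basic questions. Must a nonempty singular set contain a holomorphic disk? Is a solution smooth if it is not harmonic along any holomorphic disk? As far as we know both have remained open. The available interior regularity theorems \cite{bd, chs, dhh, hs} rest instead on quantitative hypotheses. We show that the answer to both questions is negative.

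Let $\bb$ be the unit ball of $\cc^n$ and put $\gamma=2-2/n$. We write $\Lambda^\beta$ for $C^{0,\beta}$ if $0<\beta\leq1$, and for $C^{1,\beta-1}$ if $1<\beta<2$.

\begin{theo}\label{thm:main}
For every $n\geq2$ there is a nonnegative solution $u\in C(\cb)$ of \eqref{eq:ma} in $\bb$ such that:
\begin{enumerate}[i.]
\item $u$ is locally of class $\Lambda^\beta$ for every $\beta<\gamma$;
\item $\Sing(u)=\set{u=0}\cap\bb$, and this set is nonempty and contains no holomorphic disk;
\item $u\circ f$ is not harmonic, for any nonconstant holomorphic map $f:\dd\to\bb$.
\end{enumerate}
\end{theo}

Deng, Hu, Huang, Liu, Sheng and Zhang \cite{dhh} have shown that solutions of class $\Lambda^\beta$ with $\beta>\gamma$ are smooth. So item \emph{i.} is optimal, except for the endpoint $\beta=\gamma$, which we leave open. In other words, the absence of disks does not lower the threshold for regularity. If only continuity is required, the singular set can be made much larger.

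\begin{theo}\label{thm:thick}
For every $n\geq 2$ there is a nonnegative solution $u\in C(\cb)$ of \eqref{eq:ma} satisfying ii. and iii., and whose singular set has packing dimension $2n$.
\end{theo}

Our singular sets are Wermer examples \cite{wermer}, that is, limits of curves which ramify over a dense set. We follow the method by which Dujardin \cite{dujardin} obtained solutions of the \emph{homogeneous} equation in $\cc^2$, of class $C^{1,\alpha}$, with no disk in the support of $dd^cu$. He builds nested tubes by ramifying and subdividing curves, attaches a logarithmic potential to each generation, adjusts the parameters to obtain almost critical regularity, and propagates this regularity inward from the boundary. The device of forcing a solution to vanish on a hull by means of nonnegative boundary values goes back to an example of Sibony, recalled in \cite{dujardin}.

Two new difficulties arise for \eqref{eq:ma}. First, the potential must have Monge-Amp\`ere density at least $1$ in all the gaps between the sheets. We achieve this in Section \ref{sec:sub} by using, at every generation, the scaling behind B\l ocki's example. Second, we must show that no other singularities appear, although there is no general interior estimate of Pogorelov type (see \cite{ww}). In Section \ref{sec:reg} we prove a weighted estimate for each generation, and pass to the limit by means of Savin's perturbation theorem \cite{savin}.

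\section{Towers of curves}\label{sec:tower}

In this section we construct the future singular set. The two elementary steps are those of \cite{dujardin}, written in rescaled coordinates and in arbitrary dimension.

A polynomial map $F:\cc^n\to\cc^{n-1}$ will be called \emph{regular} if $dF$ has rank $n-1$ at every point of $V\cap\cb$, where $V=\set{F=0}$. In this case there are $r,C>0$ such that for every $p$ close to $V\cap \cb$ there is a holomorphic map $s_p:\set{\abs y<r}\to\cc^n$ with
\begin{equation}\label{eq:section}
F(s_p(y))=F(p)+y,\qquad \abs{s_p(y)-p}\leq C\abs y.
\end{equation}

Given a regular $F$ and $\delta>0$, put $\Phi(x)=(x,F(x)/\delta)$. We define a new map $F'=Q\circ\Phi$, with zero set $V'$, and an exponent $\kappa$. Here $Q:\cc^n\times\cc^{n-1}\to\cc^{n-1}$ is of one of the following two types.

\medskip

\noindent\emph{Ramification.} Choose a coordinate function $\ell$ on $\cc^n$, and $a\in\dd$ such that $d\ell$ is nonzero on $\ker dF$ at every point of $V\cap\cb\cap\set{\ell=a}$. By Sard's theorem almost every $a$ will do. Put
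$$Q(x,Y)=\big(Y_1^2-(\ell(x)-a),\,Y_2,\dots,Y_{n-1}\big),\qquad\kappa=\gamma.$$

\noindent\emph{Subdivision.} Choose an integer $m\geq2$. Let $\Sigma=\dd\cap\frac1m\mathbb Z[i]$, $N=\#\Sigma$ and $q(y)=\prod_{\sigma\in\Sigma}(y-\sigma)$. Put
$$Q(x,Y)=\big(q(Y_1),\dots,q(Y_{n-1})\big),\qquad\kappa=1/N.$$

Let $E_x=d\Phi_x(\cc^n)$, with the metric induced by $\cc^{2n-1}$. We denote by $\theta(x)$ the smallest of the $n-1$ singular values of $dQ_{\Phi(x)}:E_x\to\cc^{n-1}$.

\begin{lem}\label{lem:step}
Fix a regular $F$, numbers $R\geq n$ and $\rho>0$, and the type of the step, including $\ell$ and $a$ for a ramification. There is $c>0$ such that the following holds for all small $\delta$, uniformly in $m$, where $\mathcal T=\set{x\in\cb,\ \abs{F(x)}\leq R\delta}$.
\begin{enumerate}[(i.)]
\item $F'$ is regular and $V'\cap\cb\subset\set{\abs F<n\delta}$.
\item Every point of $V\cap\cb$ is within $\rho$ of $V'$, and every point of $\mathcal T$ is within $\rho$ of $V\cap\cb$.
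\item On $\mathcal T\setminus V'$ we have
\begin{equation}\label{eq:transverse}
\abs{F'}^{n\kappa}\left(1+\frac{\kappa^2\theta^2}{\abs{F'}^2}\right)^{n-1}\geq c.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
If $\abs x\leq1$ and $Q(x,Y)=0$, then $\abs Y\leq\max(\sqrt2,\sqrt{n-1})<n$. This is the inclusion in \emph{(i.)}. The second half of \emph{(ii.)} follows from compactness. The first half is clear for a subdivision, since $0\in\Sigma$. For a ramification, let $p\in V\cap\cb$. By Rouch\'e's theorem the equation
$$y^2=\delta^2\big(\ell(s_p(y,0,\dots,0))-a\big)$$
has a solution with $\abs y<2\delta$. This gives a point of $V'$ within $2C\delta$ of $p$.

It remains to prove \eqref{eq:transverse}, and that $\theta>0$ on $V'\cap\cb$, which means that $F'$ is regular. We use the following consequence of \eqref{eq:section}. For $x\in\mathcal T$, the space $E_x$ contains $\ker dF_x\times\set0$, and for every $\eta\in\cc^{n-1}$ it contains a vector $(\delta\xi,\eta)$ with $\abs\xi\leq C\abs\eta$.

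\medskip

Consider first a ramification. Since $n\gamma=2(n-1)$, the left hand side of \eqref{eq:transverse} equals $(\abs{F'}^2+\gamma^2\theta^2)^{n-1}$. So we must bound $\abs{F'}+\theta$ from below on $\mathcal T$. If this is impossible, there are $\delta_j\to0$, and points $x_j$ in the corresponding tubes, at which $\abs{F'}+\theta\to0$. We may assume that $(x_j,F(x_j)/\delta_j)$ converges to some $(x,Y)$. Then $x\in V\cap\cb$, $Q(x,Y)=0$, and $E_{x_j}$ converges to $\ker dF_x\times\cc^{n-1}$. Hence
$$dQ=(2Y_1dY_1-d\ell,\,dY_2,\dots,dY_{n-1})$$
is not surjective on this space. This forces $Y_1=0$, so $\ell(x)=a$, and $d\ell=0$ on $\ker dF_x$. This contradicts the choice of $a$.

For a subdivision we need the following estimate, whose proof is postponed. It plays the role of the bound on the potentials of grids in \cite[\S2]{dujardin}.

\begin{lem}\label{lem:grid}
There is an absolute constant $C_0$ such that $\abs{q(y)}\geq e^{-C_0N}\dist(y,\Sigma)$ for all $y\in\cc$, and $\abs{q'(y)}\geq e^{-C_0N}$ whenever $\dist(y,\Sigma)\leq 1/(4mN)$.
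\end{lem}

Write $Y=F(x)/\delta$. The above description of $E_x$ gives $\theta\geq\frac12\min_j\abs{q'(Y_j)}$ for small $\delta$. Let $C_1$ be a large absolute constant. If $\abs{F'}\geq e^{-C_1N}$, then \eqref{eq:transverse} holds with $c=e^{-nC_1}$. Otherwise, since $m\leq N$, we have
$$\dist(Y_j,\Sigma)\leq e^{(C_0-C_1)N}\leq 1/(4mN)\quad\text{for every }j.$$
Thus $\theta\geq e^{-C_0N}/2$, and $\abs{F'}\leq\min(1,\theta^2/N^2)$. As $n/N\leq n-1$, the left hand side of \eqref{eq:transverse} is then at least $\big(\theta^2/(N^2\abs{F'})\big)^{n-1}\geq1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:grid}]
Let $\sigma$ be a point of $\Sigma$ closest to $y$, and $d=\abs{y-\sigma}$. For $\sigma'\neq\sigma$ we have $\abs{y-\sigma'}\geq\abs{\sigma-\sigma'}/2\geq 1/(2m)$. The number $\nu(r)$ of points $\sigma'\neq\sigma$ of $\Sigma$ within distance $r$ of $\sigma$ is $O(Nr^2)$. Therefore
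$$\sum_{\sigma'\neq\sigma}\log^+\frac1{\abs{\sigma-\sigma'}}=\int_0^1\frac{\nu(r)}r\,dr=O(N),$$
which proves the first estimate. If $0<d\leq1/(4mN)$, then $\abs{q'(y)/q(y)}\geq 1/d-2mN\geq1/(2d)$. The second estimate follows after increasing $C_0$, and extends to $d=0$ by continuity.
\end{proof}

We now iterate, starting from $F_0(x)=(x_2,\dots,x_n)$. Step number $k\geq 0$ produces $F_{k+1}$ from $F_k$. We put
$$V_k=\set{F_k=0},\qquad X_k=\set{x\in\cb,\ \abs{F_k(x)}\leq R_k\delta_k}.$$
Infinitely many steps are ramifications. Their data $(\ell_k,a_k)$ are chosen so that for every coordinate function $\ell$ and every disk $\Delta\subset\dd$, there are infinitely many $k$ with $\ell_k=\ell$ and $a_k\in\Delta$.

The order of the choices matters. At step $k$ we first fix $R_k\geq n$, a number $\rho_k>0$ with $\rho_0\leq1/4$ and $\rho_k\leq\rho_{k-1}/2$, and $(\ell_k,a_k)$ if the step is a ramification. Next we take $\delta_k$ so small that Lemma \ref{lem:step} applies and
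\begin{equation}\label{eq:nested}
R_k\delta_k\leq2^{-k},\qquad X_k\subset\set{\abs{F_{k-1}}\leq n\delta_{k-1}}\quad(k\geq1).
\end{equation}
The inclusion can be achieved thanks to item \emph{(i.)} at the previous step. Further upper bounds on $\delta_k$ will be imposed later. If the step is a subdivision, $m_k$ is chosen last. The compact sets $X_k$ decrease, and we put $X=\bigcap_kX_k$.

\begin{prop}\label{prop:wermer}
The set $X$ meets $\bb$ and contains no holomorphic disk. Every point of $X$ is within $\rho_k$ of $V_k\cap\cb$.

Assume in addition that there are infinitely many subdivisions, and that at each of them $m_k$ is large enough and $\rho_{k+1}\leq1/m_k$. Then $X\cap\bb$ has packing dimension $2n$.
\end{prop}

\begin{proof}
The assertion on distances is part of Lemma \ref{lem:step}\emph{(ii.)}. Conversely, let $x_k\in V_k$ with $\abs{x_k}\leq1-2\rho_k$. The same item gives points $x_j\in V_j\cap\cb$, for $j>k$, with $\abs{x_j-x_{j-1}}\leq\rho_{j-1}$. Their limit belongs to $X$. Hence
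\begin{equation}\label{eq:close}
\dist(x,X)\leq2\rho_k\quad\text{if }x\in V_k\text{ and }\abs x\leq1-2\rho_k.
\end{equation}
Taking $k=0$ and $x=0$, we see that $X$ meets $\bb$.

The absence of disks is Wermer's argument. Suppose that $f:\dd\to X$ is holomorphic and nonconstant. Choose a coordinate function $\ell$ and a closed disk $\Delta\subset\dd$ on which $\ell\circ f$ is injective. The image of the interior of $\Delta$ contains some disk $D(b,2r)\subset\dd$. There are arbitrarily large $k$ with $\ell_k=\ell$ and $a_k\in D(b,r)$. Let $h$ be the first component of $F_k\circ f/\delta_k$. Since $f(\dd)\subset X_{k+1}$, on $\fr\Delta$ we have
$$\abs{h^2-(\ell\circ f-a_k)}\leq2^{-k-1}<r\leq\abs{\ell\circ f-a_k}.$$
By Rouch\'e's theorem $h^2$ has exactly one zero in $\Delta$, counted with multiplicity. This is absurd.

Finally, let step $k\geq1$ be a subdivision. Choose $r_k<2^{-k}$ such that $\abs{F_k}<\delta_k/2$ on $B(p,r_k)$ for all $p\in V_k\cap\cb$. Let $p\in V_k$ with $\abs p\leq1-2^{1-k}$, and $x\in B(p,r_k)$. The point $F_k(x)/\delta_k$ is within $\sqrt n/m_k$ of $\Sigma^{n-1}$. By \eqref{eq:section}, $x$ is within $C/m_k$ of $V_{k+1}$, with $C$ independent of $m_k$. For large $m_k$ it is then within $(C+2)/m_k$ of $X$, by \eqref{eq:close}. Comparing volumes, we need at least $c\,m_k^{2n}$ balls of radius $1/m_k$ to cover $X\cap B(p,2r_k)$, where $c>0$ depends neither on $p$ nor on $m_k$. We take $m_k\geq k$ so large that $c\geq m_k^{-1/k}$.

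An open set meeting $X\cap\bb$ contains such a ball $B(p,2r_k)$ for every large subdivision index $k$. So every nonempty relatively open subset of $X\cap\bb$ has upper box dimension $2n$. By Baire's theorem, every countable cover of $X\cap\bb$ has a member of upper box dimension $2n$. This is the assertion on the packing dimension (see \cite[Chap.~3]{falconer}).
\end{proof}

\section{A subsolution vanishing on $X$}\label{sec:sub}

We now attach a potential to each generation, and fix the numbers $R_k$. Call an index $k$ \emph{good} if $k=0$ or if step $k-1$ is a ramification.

\begin{thm}\label{thm:sub}
The $R_k$ can be chosen so that, if each $\delta_k$ is small enough, there are continuous psh functions $\psi_k\geq0$ on $\cc^n$ with the following properties. The function $\psi_k$ depends only on steps $0,\dots,k-1$.
\begin{enumerate}[(i.)]
\item $\psi_k$ vanishes on $V_k\cap\cb$, it is smooth outside $V_k$, and $\MA(\psi_k)\geq1$ on $\bb\setminus V_k$.
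\item If $x\in\bb\setminus X$, then $\liminf_k\psi_k(x)>0$.
\item If $k$ is good, $\psi_k$ is Lipschitz on $B(0,2)$, and its derivatives of order at most $4$ are $O(\abs{F_k}^{-4})$ there.
\item As $\delta_k\to0$, $\psi_{k+1}-\psi_k$ tends to $0$ uniformly on $\cb$, and uniformly in $m_k$. If all steps are ramifications, it tends to $0$ in $\Lambda^\beta(\cb)$ for every $\beta<\gamma$.
\end{enumerate}
\end{thm}

\begin{proof}
We denote by $\mathcal L_v(\xi)=\sum v_{j\bar k}\xi_j\bar\xi_k$ the Levi form of a function $v$. The proof rests on the next lemma, which is established at the end of the section.

\begin{lem}\label{lem:levi}
Let $g$ be a smooth strictly psh function on $\cc^d$, let $Q$ be a holomorphic map on $\cc^d$, and $0<\kappa\leq2$. Then $H=\log(1+e^g\abs Q^\kappa)$ is continuous and psh. If $\abs Q^\kappa\leq M$ on a compact set $\mathcal K$, then on $\mathcal K\setminus\set{Q=0}$ we have
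$$\mathcal L_H(\xi)\geq c\abs Q^\kappa\left(\abs\xi^2+\kappa^2\frac{\abs{dQ(\xi)}^2}{\abs Q^2}\right),$$
where $c>0$ depends only on $g$, $\mathcal K$ and $M$.
\end{lem}

We construct psh functions of the form
\begin{equation}\label{eq:form}
\Theta_k=b_k\log\left(1+e^{g_k}\abs{F_k}^{\kappa_k}\right),
\end{equation}
with $b_k>0$ and $g_k$ smooth, such that
\begin{equation}\label{eq:theta}
\MA(\Theta_k)\geq1\quad\text{on }X_{k-1}\setminus V_k.
\end{equation}
Here $X_{-1}=\cb$, $\kappa_0=\gamma$, and $\kappa_k$ is the exponent of step $k-1$ for $k\geq 1$.

For $k=0$ take $g_0=\abs x^2$. Lemma \ref{lem:levi} gives $\MA(\Theta_0)\geq c\,b_0^n(\abs{F_0}^2+\gamma^2)^{n-1}$ on $\cb\setminus V_0$, so \eqref{eq:theta} holds for large $b_0$.

Assume that $\Theta_k$ has been constructed. There are $0<c_k\leq C_k$ such that
$$c_k\abs{F_k}^{\kappa_k}\leq\Theta_k\leq C_k\abs{F_k}^{\kappa_k}\quad\text{on }\cb.$$
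We put
$$R_k=n(3C_k/c_k)^{1/\kappa_k},\qquad\eta_k=C_k(n\delta_k)^{\kappa_k}.$$
Note that $R_k$ does not depend on $\delta_k$. Fix a smooth convex function $\chi$ with $\chi(t)=0$ for $t\leq1$ and $\chi(t)=t-2$ for $t\geq3$. The function $\widetilde\Theta_k=\eta_k\chi(\Theta_k/\eta_k)$ is nonnegative, psh and smooth on $\cc^n$, and
\begin{equation}\label{eq:trunc}
\widetilde\Theta_k=0\ \text{ on }\cb\cap\set{\abs{F_k}\leq n\delta_k},\qquad
\widetilde\Theta_k=\Theta_k-2\eta_k\geq\eta_k\ \text{ on }\cb\setminus X_k.
\end{equation}

The truncation destroys the lower bound on the density inside $X_k$, and the next term restores it. Let $\delta$, $\Phi$, $Q$, $\kappa$ be the data of step $k$. Put
$$H(x,Y)=\log\left(1+e^{\abs x^2}(1+\abs Y^2)\abs{Q(x,Y)}^\kappa\right),\qquad\Theta_{k+1}=K\delta^\gamma H\circ\Phi,$$
where $K$ is to be chosen. This function is of the form \eqref{eq:form}.

We apply Lemma \ref{lem:levi} with $g=\abs x^2+\log(1+\abs Y^2)$ and $\mathcal K=\set{\abs x\leq1,\ \abs Y\leq R_k}$. On this set $\abs Q^\kappa$ is bounded independently of $m$. For $x\in X_k\setminus V_{k+1}$, the determinant of $\mathcal L_H$ in an orthonormal basis of $E_x$ is therefore at least a constant times the left hand side of \eqref{eq:transverse}. So it is bounded below. Moreover, since $F_k$ is regular,
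$$\det(d\Phi^*d\Phi)=\det(I+\delta^{-2}dF_k^*dF_k)\geq c\,\delta^{-2(n-1)}\quad\text{on }X_k.$$
Consequently
$$\MA(\Theta_{k+1})\geq cK^n\delta^{n\gamma-2(n-1)}=cK^n\quad\text{on }X_k\setminus V_{k+1},$$
with $c>0$ independent of $\delta$ and $m$. We thus obtain \eqref{eq:theta} with a constant $K$ which is \emph{independent of $\delta_k$ and $m_k$}.

\medskip

Now define
$$\psi_k=\sum_{j<k}\widetilde\Theta_j+\Theta_k.$$
By Lemma \ref{lem:step}\emph{(i.)} and \eqref{eq:nested}, $V_k\cap\cb\subset\set{\abs{F_j}\leq n\delta_j}$ for all $j<k$. So $\psi_k$ vanishes there, by \eqref{eq:trunc}. Let $x\in\bb\setminus V_k$. If $x\in X_{k-1}$, then $\MA(\Theta_k)\geq1$ at $x$. Otherwise $x\in X_{j-1}\setminus X_j$ for some $j<k$, and $\MA(\widetilde\Theta_j)=\MA(\Theta_j)\geq1$ at $x$. All the terms of the sum are psh, so \emph{(i.)} follows.

If $x\in\bb\setminus X_j$, then $\psi_k(x)\geq\eta_j$ for all $k>j$. This gives \emph{(ii.)}. Item \emph{(iii.)} follows from \eqref{eq:form}, because $\kappa_k=\gamma\geq1$ for good $k$.

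\medskip

To prove \emph{(iv.)}, write $\psi_{k+1}-\psi_k=(\widetilde\Theta_k-\Theta_k)+\Theta_{k+1}$. The first term is bounded by $2\eta_k$. For both types of step, $\abs Q^\kappa\leq C(1+\abs Y)^4$ when $\abs x\leq 1$, with $C$ independent of $m$. So the second term is $O(\delta^\gamma\abs{\log\delta})$ on $\cb$. This proves the first assertion.

Assume now that all steps are ramifications. By the Arzel\`a-Ascoli theorem, it is enough to show that $\psi_{k+1}-\psi_k$ stays bounded in $\Lambda^\gamma(\cb)$. Put $M=C_kn^\gamma$. Then $\psi_{k+1}-\psi_k=\delta^\gamma G\circ\Phi$, where
$$G=KH+M(\chi-\mathrm{id})(S/M),\qquad S(x,Y)=b_k\delta^{-\gamma}\log\left(1+\delta^\gamma e^{g_k(x)}\abs Y^\gamma\right).$$
We claim that on $\cb\times\cc^{n-1}$ the derivative $dG$ is bounded, and is $(\gamma-1)$-H\"older if $n\geq3$, uniformly for small $\delta$.

Indeed, on bounded sets $G$ is bounded in $\Lambda^\gamma$, because $y\mapsto\abs y^\gamma$ is locally in $\Lambda^\gamma$. The function $S$ increases with $\abs Y$ and tends to $b_ke^{g_k}\abs Y^\gamma$ as $\delta\to0$. So the second term of $G$ is constant for $\abs Y$ larger than a fixed number. Finally, for large $\abs Y$ we have $\abs Q\geq c(\abs{Y_1}^2+1)$. Hence the first and second derivatives of $\log\abs Q$, and therefore those of $H$, are bounded there. This proves the claim.

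The first and second derivatives of $\Phi$ on $\cb$ are $O(1/\delta)$. Thus $d(\delta^\gamma G\circ\Phi)=O(\delta^{\gamma-1})$. For $n\geq3$ its H\"older seminorm of exponent $\gamma-1$ is $O\big(\delta^\gamma(\delta^{-\gamma}+\delta^{-1})\big)=O(1)$. The theorem is proved.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:levi}]
Put $\lambda=\log\abs Q$ and $s=\kappa\lambda+g$. Then $H=\phi(s)$, where $\phi(s)=\log(1+e^s)$ is convex and increasing, so $H$ is psh. On $\mathcal K$ we have
$$\phi'(s)\geq\phi''(s)=\frac{e^s}{(1+e^s)^2}\geq c\abs Q^\kappa.$$
Hence $\mathcal L_H\geq c\abs Q^\kappa(\mathcal L_s+\abs{\fr s}^2)$. For every $\e>0$,
$$\abs{\fr s}^2\geq\frac\e{1+\e}\kappa^2\abs{\fr\lambda}^2-\e\abs{\fr g}^2.$$
Fix $\e$ such that $\e\abs{\fr g}^2\leq\mathcal L_g/2$ on $\mathcal K$. Since $\mathcal L_\lambda\geq0$ and $\kappa\geq\kappa^2/2$, we get
$$\mathcal L_s+\abs{\fr s}^2\geq\tfrac12\mathcal L_g+c\kappa^2\big(2\mathcal L_\lambda+4\abs{\fr\lambda}^2\big).$$
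Computing the Levi form of $\abs Q^2=e^{2\lambda}$ shows that the last bracket equals $\abs{dQ}^2/\abs Q^2$.
\end{proof}

\section{Regularity of the solution}\label{sec:reg}

Every continuous function $\varphi$ on $\fr\bb$ is the boundary value of a unique solution $u[\varphi]\in C(\cb)$ of \eqref{eq:ma}. It dominates every continuous psh function $v$ with $\MA(v)\geq1$ and $v\leq\varphi$ on $\fr\bb$, and $\norm{u[\varphi]-u[\varphi']}_\infty\leq\norm{\varphi-\varphi'}_\infty$ \cite{bt}. If $\varphi$ is smooth, then $u[\varphi]$ is smooth on $\cb$ \cite{ckns}.

\subsection{Smoothness outside an algebraic set}

We first show that moderate singularities of the boundary values cannot spread beyond an algebraic set which contains them.

\begin{prop}\label{prop:weighted}
Let $F\not\equiv0$ be a polynomial map on $\cc^n$ and $V=\set{F=0}$. Let $\varphi$ be Lipschitz on $B(0,2)$ and smooth outside $V$, with derivatives of order at most $4$ which are $O(\abs F^{-4})$. Then $u[\varphi]$ is smooth in $\bb\setminus V$.
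\end{prop}

The proof is a weighted version of the boundary estimates of \cite{ckns}, combined with the barrier $\log\abs F$, an idea which goes back to Tsuji \cite{tsuji}.

\begin{proof}
We may assume that $F$ is $1$-Lipschitz and bounded by $1$ on $B(0,2)$. Let $\varphi_\e$ be the standard mollifications of $\varphi$. They are uniformly bounded and uniformly Lipschitz near $\cb$. Fix $p\in\fr\bb\setminus V$ and put $d=\abs{F(p)}$. The letter $D$ will denote various quantities of the form $Cd^{-A}$, with $C$ and $A$ independent of $p$ and $\e$.

We have $\norm{\varphi_\e}_{C^4(B(p,d/4))}\leq D$. For $\e\leq d/4$ this follows from the bounds on the derivatives of $\varphi$, and for $\e\geq d/4$ from the Lipschitz bound. Let $v=u[\varphi_\e]$ and $L=\sum v^{j\bar k}\fr_j\fr_{\bar k}$. Our main task is to prove that
\begin{equation}\label{eq:boundary}
\Delta v(p)\leq D.
\end{equation}

Suppose that $h$ is smooth near $\cb$, that $\abs h\leq C$ on $\fr\bb$, and that $\norm h_{C^2(B(p,d/4))}\leq D$. Then for all $x\in\fr\bb$,
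$$\abs{h(x)-h(p)-dh_p(x-p)}\leq D\abs{x-p}^2=2D\re(1-\langle x,p\rangle).$$
So there are real affine functions $a^\pm$, with gradients bounded by $D$, such that $a^-\leq h\leq a^+$ on $\fr\bb$, with equality at $p$.

We apply this first to $h=\varphi_\e$. By comparison, $a^-+\abs x^2-1\leq v\leq a^+$ in $\bb$, hence $\abs{dv_p}\leq D$. Differentiating the boundary condition twice, we obtain $\abs{d^2v_p(\xi,\xi')}\leq D$ for all unit vectors $\xi,\xi'$ tangent to $\fr\bb$ at $p$.

Next, let $S$ be a skew-Hermitian matrix of bounded norm, and let $T$ be the vector field $x\mapsto Sx$. Its flow preserves $\bb$ and the equation. So $L(Tv)=0$ in $\bb$, and $Tv=T\varphi_\e$ on $\fr\bb$. Taking $h=T\varphi_\e$, the maximum principle gives $a^-\leq Tv\leq a^+$ in $\bb$. Thus the normal derivative of $Tv$ at $p$ is bounded by $D$. Every tangent vector at $p$ is of the form $Sp$, so the mixed tangential-normal second derivatives of $v$ at $p$ are bounded by $D$.

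\medskip

We now bound $\mathcal L_v$ from below on the complex tangent space at $p$. Given a unit vector in this space, choose unitary coordinates $x=(x_1,x')$ in which it is the first basis vector. Then $p=(0,p')$. Put
$$\bar v(x)=\frac1{2\pi}\int_0^{2\pi}v(e^{it}x_1,x')\,dt,\qquad
\bar\varphi(x')=\bar v\big(\sqrt{1-\abs{x'}^2},x'\big).$$
By the concavity of $\det^{1/n}$ we have $\MA(\bar v)\geq1$. By subharmonicity in $x_1$ we have $\bar v(x)\leq\bar\varphi(x')$, with equality on $\fr\bb$.

Let $r=d^2/100$ and $\Omega=\bb\cap\set{\abs{x'-p'}<r}$, so that $\overline\Omega\subset B(p,d/4)$. Let $w(\tau,x')$ be the mean of $\varphi_\e(\tau e^{it},x')$ over $t$. This is an even function of $\tau$, and $\bar\varphi(x')=w(\sqrt{1-\abs{x'}^2},x')$. Using, once or twice, the identity
$$\frac{\fr}{\fr s}\,w(\sqrt s,x')=\frac12\int_0^1w_{\tau\tau}(t\sqrt s,x')\,dt,$$
we see that the second derivatives of $\bar\varphi$ on $\Omega$ are controlled by $\norm{\varphi_\e}_{C^4(B(p,d/4))}$, hence by $D$.

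For $0<c\leq1$ consider
$$W(x)=\bar v(x)-\bar\varphi(x')+c(1-\abs x^2)-r^{-2}\abs{x'-p'}^2.$$
Then $W\leq0$ on $\fr\Omega$. At an interior maximum we would have $\bar v_{1\bar1}\leq c$ and $\bar v_{j\bar j}\leq D$ for $j\geq2$. Hadamard's inequality would then give $1\leq cD^{n-1}$. So for $c=\frac12D^{1-n}$ we have $W\leq0$ in $\Omega$. At the point $(0,tp')$ this reads
$$\bar v\big(\sqrt{1-t^2},tp'\big)-\bar v(0,tp')\geq c(1-t^2)-r^{-2}(1-t)^2.$$
As $t\to1$, the left hand side is $(1-t^2)(v_{1\bar1}(p)+o(1))$. Hence $v_{1\bar1}(p)\geq c$.

Let $P$ be the complex tangential block of the matrix $(v_{j\bar k}(p))$, and let $b$ be the column of its mixed entries. We have shown that $D^{-1}I\leq P\leq DI$ and $\abs b\leq D$. By the equation, the remaining diagonal entry equals $1/\det P+b^*P^{-1}b$, which is at most $D$. This proves \eqref{eq:boundary}.

\medskip

For a smooth solution of \eqref{eq:ma}, the Aubin-Yau inequality reads $L\log\Delta v\geq0$ (see \cite{yau}; both the flat background and the Ricci curvature contribute zero). Since $\log\abs F$ is psh, the function $\log\Delta v+A\log\abs F$ is $L$-subharmonic in $\bb\setminus V$. It tends to $-\infty$ along $V$. By \eqref{eq:boundary} and the maximum principle, $\Delta v\leq C\abs F^{-A}$ in $\bb$, uniformly in $\e$.

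A bound on the Laplacian of a bounded solution of \eqref{eq:ma} implies interior $C^{2,\alpha}$ bounds \cite{wang}, hence bounds of all orders. As $u[\varphi_\e]\to u[\varphi]$ uniformly, the proposition follows.
\end{proof}

The constants in this estimate deteriorate along the tower. To pass to the limit we use the stability of smoothness under uniform perturbations.

\begin{lem}\label{lem:savin}
Let $v$ be a smooth solution of \eqref{eq:ma} in an open set $U$, and let $Z\subset U$ be compact. There is $\e>0$ such that every solution $u$ in $U$ with $\abs{u-v}\leq\e$ is smooth near $Z$.
\end{lem}

\begin{proof}
Savin's theorem \cite{savin} applies to continuous degenerate elliptic operators $\mathcal F(M,x)$ which satisfy $\mathcal F(0,x)=0$, and are $C^2$ and uniformly elliptic for $M$ near $0$. It states that a viscosity solution of $\mathcal F(d^2w,x)=0$ in a ball, with small enough uniform norm, is $C^{2,\alpha}$ in the half ball.

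Let $\det_+$ be the product of the positive parts of the eigenvalues. Solutions of \eqref{eq:ma} are viscosity solutions of $\det_+(u_{j\bar k})=1$ (see \cite{egz} and \cite[\S2]{ww}). We apply the theorem to $w=u-v$ and to the equation $\det_+(v_{j\bar k}(x)+w_{j\bar k})-1=0$, in finitely many balls whose halves cover $Z$. Schauder estimates give higher regularity.
\end{proof}

\subsection{H\"older regularity from the boundary}

The next statement is a variant of the interior $C^{1,1}$ estimate of Bedford and Taylor \cite{bt}, and we use their argument with automorphisms.

\begin{lem}\label{lem:holder}
If $0<\beta<2$ and $\varphi\in\Lambda^\beta(\cb)$, then $u[\varphi]$ is locally of class $\Lambda^\beta$ in $\bb$.
\end{lem}

\begin{proof}
By approximation it is enough to obtain interior bounds in terms of $\norm\varphi_{\Lambda^\beta}$ when $\varphi$ and $u=u[\varphi]$ are smooth. For small $a\in\cc^n$, let $T_a$ be the automorphism of $\bb$ given by the time one map of the vector field $Z_a(x)=a-\langle x,a\rangle x$. Then $T_a(x)=x+Z_a(x)+O(\abs a^2)$. The function $\abs{\det dT_a}^{2/n}$ is smooth in $(a,x)$ and equals $1$ for $a=0$. For $x\in\bb$, the real linear map $a\mapsto Z_a(x)$ is invertible.

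If $\beta\leq1$, the superadditivity of $\det^{1/n}$ and the comparison principle give
$$u\circ T_a-C\abs a^\beta+C\abs a(\abs x^2-1)\leq u.$$
So $u$ is locally $\beta$-H\"older. If $\beta>1$, this shows that $u$ is locally Lipschitz. In the same way we obtain
$$\tfrac12(u\circ T_a+u\circ T_{-a})-C\abs a^\beta+C\abs a^2(\abs x^2-1)\leq u.$$
Hence $u(x+h)+u(x-h)-2u(x)\leq C\abs h^\beta$, locally uniformly. Averaging over $\abs h=2r$ and using Jensen's formula, we find that $\Delta u$ has mass $O(r^{2n-2+\beta})$ on balls of radius $r$. The classical estimate for Newtonian potentials (see \cite[\S3.1]{dujardin}) then bounds $u$ locally in $C^{1,\beta-1}$.
\end{proof}

\subsection{Conclusion}\label{subs:conclusion}

For Theorem \ref{thm:main}, all steps are ramifications. For Theorem \ref{thm:thick}, ramifications and subdivisions alternate, and $m_k$ and $\rho_{k+1}$ are as in Proposition \ref{prop:wermer}. In both cases there are infinitely many good indices. It remains to specify how small $\delta_k$ must be.

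Assume that steps $0,\dots,k-1$ have been carried out, and let $u_k=u[\psi_k]$. Since $V_k$ has zero volume, Theorem \ref{thm:sub}\emph{(i.)} shows that $\psi_k$ is a subsolution in $\bb$. So $u_k\geq\psi_k\geq0$. On the other hand, $u_k$ is subharmonic on the curve $V_k\cap\bb$ and vanishes on $V_k\cap\fr\bb$. Therefore
\begin{equation}\label{eq:zero}
u_k=0\quad\text{on }V_k\cap\cb.
\end{equation}

If $k\geq1$ is good, Theorem \ref{thm:sub}\emph{(iii.)} and Proposition \ref{prop:weighted} show that $u_k$ is smooth in $\bb\setminus V_k$. By Lemma \ref{lem:step}\emph{(i.)}, this open set contains the compact set
$$Z_k=\set{\abs x\leq1-2^{-k},\ \abs{F_{k-1}(x)}\geq n\delta_{k-1}}.$$
Let $\e_k\leq1$ be given by Lemma \ref{lem:savin} for $u_k$ and $Z_k$. For the other indices put $\e_k=1$.

By Theorem \ref{thm:sub}\emph{(iv.)}, we can take $\delta_k$ so small that
$$\sup_{\cb}\abs{\psi_{k+1}-\psi_k}\leq2^{-k-1}\min_{j\leq k}\e_j,$$
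whatever the subsequent choice of $m_k$. For Theorem \ref{thm:main} we also require $\norm{\psi_{k+1}-\psi_k}_{\Lambda^{\beta_k}(\cb)}\leq2^{-k}$, where $(\beta_k)$ is a fixed sequence increasing strictly to $\gamma$.

Then $\psi_k$ converges uniformly on $\cb$ to a function $\psi$. The functions $u_k$ converge uniformly to $u=u[\psi]$, and $\abs{u-u_k}\leq\e_k$ for every $k$.

\medskip

By the choice of $\e_k$, the solution $u$ is smooth near $Z_k$ for every good $k\geq1$. A point of $\bb\setminus X$ belongs to $Z_k$ for all large $k$. So $u$ is smooth in $\bb\setminus X$. It is also positive there, by Theorem \ref{thm:sub}\emph{(ii.)} and the inequality $u\geq\psi$. By \eqref{eq:zero} and Proposition \ref{prop:wermer}, $u=0$ on $X$.

Suppose that $u$ is $C^2$ near some $p\in X\cap\bb$. By the equation it is strictly psh there. So for some $c,r>0$, the function $u-c\abs{x-p}^2$ is psh near $\overline{B(p,r)}\subset\bb$. Choose $p_k\in V_k$ converging to $p$. The maximum principle on $V_k\cap B(p,r)$, together with \eqref{eq:zero}, gives
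$$-c\abs{p_k-p}^2\leq u(p_k)-c\abs{p_k-p}^2\leq\norm{u-u_k}_\infty-cr^2.$$
This is impossible for large $k$.

We conclude that $\Sing(u)=\set{u=0}\cap\bb=X\cap\bb$. Proposition \ref{prop:wermer} now gives item \emph{ii.}, as well as the packing dimension in Theorem \ref{thm:thick}. If $f:\dd\to\bb$ is holomorphic and nonconstant, then $f(\dd)\not\subset X$. So there is a point where $f\notin X$ and $f'\neq0$, and $\Delta(u\circ f)>0$ near it. This is item \emph{iii.} Finally, in the case of Theorem \ref{thm:main}, we have $\psi\in\Lambda^\beta(\cb)$ for all $\beta<\gamma$, and item \emph{i.} follows from Lemma \ref{lem:holder}. Both theorems are proved. \hfill$\square$

\section{Further remarks}

\subsection{Smooth curves as singular sets}

One may start from any regular map $F_0$ whose zero set $V_0$ meets $\bb$. Indeed, the sum of $\abs{F_0}$ and of the smallest singular value of $dF_0$ is bounded below on $\cb$, so \eqref{eq:theta} still holds for $k=0$. The arguments of \S\ref{subs:conclusion} show that $u_0$ is locally of class $\Lambda^\gamma$, and that its singular set is exactly $V_0\cap\bb$. Thus every curve of this kind is the singular set of a solution with critical regularity, as is the line in B\l ocki's example.

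\subsection{Hausdorff dimension}

The tube $X_k$ is covered by $C\delta_k^{-2}$ balls of radius $\delta_k$, where $C$ depends on $k$ but not on $\delta_k$. So if the $\delta_k$ decrease fast enough, $X$ has Hausdorff dimension at most $2$, even in Theorem \ref{thm:thick}. We do not know how to avoid such a decrease, since $\delta_k$ is chosen after the threshold $\e_k$, on which we have no useful lower bound. This is why subdivision yields full packing dimension here, whereas in \cite{dujardin} it yields full Hausdorff dimension.

\subsection{Questions}
\begin{itemize}
\item[-] Does the singular set of a solution of class $\Lambda^\gamma$, if nonempty, contain a holomorphic disk? For $n=2$ this is a question about Lipschitz solutions.
\item[-] Can a singular set without holomorphic disks be non pluripolar?
\item[-] The set $\bb\setminus X$ carries the Ricci-flat metric $dd^cu$. What does its metric completion look like near $X$?
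\end{itemize}

\end{document}
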